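# Diagonal cycles on Shimura curves and second derivatives of triple product $p$-adic $L$-functions

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Monodromy modules and change of weights. 3. Units and symbols on the $p$-adic upper half plane. 4. Cohomology classes attached to modular forms. 5. The $p$-adic Abel–Jacobi image of the diagonal cycle. 6. Derivatives of triple product $p$-adic $L$-functions. 7. Appendix.

## 1 Introduction

Let $f_1,f_2,f_3$ be elliptic newforms with trivial character and even weights $k_i\ge 2$, and let $p$ be a prime. We suppose that the weights are balanced, i.e. each is smaller than the sum of the other two. In this introduction the three forms have the same square free level; more general levels are allowed from section 4 on. The root number of $L(f_1\times f_2\times f_3,s)$ at infinity is $-1$. We consider the case where the finite primes with root number $-1$ are even in number and include $p$, and we write $pN^-$ for their product.

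The complex $L$-function then vanishes at its centre. The cycle expected to account for this zero is the diagonal cycle of Gross, Kudla and Schoen. It lives on a product of three Kuga–Sato varieties over the Shimura curve $X$ of discriminant $pN^-$. Its Abel–Jacobi image is a class
$$\kappa\in H^1(\mathbb Q,V),$$
where $V$ is the self-dual twist of the eight-dimensional Galois representation attached to $(f_1,f_2,f_3)$.

When the $f_i$ move in Coleman families, of weights $k_i+s_i$, the root number at $p$ changes to $+1$. Square roots of the central values in the balanced range are interpolated by a $p$-adic $L$-function $\Theta(s_1,s_2,s_3)$, due to Greenberg and Seveso [GSe] and, in the ordinary case, to Hsieh [Hs]. We prove that $\Theta$ vanishes to order at least two at the origin and that its Hessian is a linear function of $\kappa$.

For Heegner points, formulas of this type were found by Bertolini and Darmon [BD1], [BD2]. For Heegner cycles of higher weight they are due to Iovita and Spiess [IS] and Seveso [Se]. In all of them the cycle itself appears, rather than its height. Our result is the corresponding $p$-adic form of the Gross–Kudla conjecture [GK], in all balanced even weights. We know of no earlier such formula, even in weight $(2,2,2)$.

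To state it, let $\mathcal L_i$ be the $\mathcal L$-invariant of $f_i$. The Dieudonné module of $f_i$ has a basis $\omega_i,\eta_i$, where $\omega_i$ spans the Hodge line and $\eta_i$ spans the kernel of the monodromy operator. The Bloch–Kato logarithm of $\kappa$ at $p$ has the form
$$\log\kappa=\ell_0\,\eta_1\eta_2\eta_3+\ell_1\,\omega_1\eta_2\eta_3+\ell_2\,\eta_1\omega_2\eta_3+\ell_3\,\eta_1\eta_2\omega_3 .$$
Define linear forms
$$\rho_1=\tfrac12(s_2+s_3-s_1),\qquad \sigma_1=\tfrac12\big((\mathcal L_2-\mathcal L_1)s_2-(\mathcal L_3-\mathcal L_1)s_3\big),\tag{1}$$
and define $\rho_2,\sigma_2,\rho_3,\sigma_3$ by permuting the indices cyclically. The main result (Theorem 6.3) is the formula
$$\Theta(s)=\ell_1\rho_1\sigma_1+\ell_2\rho_2\sigma_2+\ell_3\rho_3\sigma_3+(\text{terms of order}\ge3).$$

Suppose that the $\mathcal L_i$ are not all equal. Then the Hessian determines $\ell_1,\ell_2,\ell_3$, and a zero of order exactly two forces the diagonal cycle to have infinite order. On the plane $s_3=s_1+s_2$ an Euler factor can be removed from $\Theta$, and the resulting function satisfies
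$$\Theta^*(s_1,s_2)=\ell_2s_1-\ell_1s_2+(\text{terms of order}\ge2).$$
This second formula stays non-degenerate when $f_1=f_2=f_3$, the case of the symmetric cube.

These formulas fall short of the conjecture of Beilinson and Bloch. We do not show that a simple zero of the complex $L$-function makes one of the $\ell_i$ non-zero, and we do not compute $\ell_0$.

At primes of good reduction, Darmon and Rotger [DR] expressed coordinates of $\log\kappa$ as values of the *unbalanced* $p$-adic $L$-functions; see also [BLZ] and [BSV]. With our signs the central values in the unbalanced ranges all vanish. The reduction of diagonal cycles at primes dividing the discriminant was studied with $\ell$-adic coefficients by Wang [Wa]. In weight two, $\ell_1,\ell_2,\ell_3$ are coordinates on the $p$-adic intermediate Jacobian of Raskind and Xarles [RX].

The proof has three steps. As in [IS], it rests on the Čerednik–Drinfeld uniformisation $X=\Gamma\backslash\mathcal H_p$, but we do not compute in log-crystalline cohomology.

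In sections 2 and 4 we change Hodge–Tate weights by modifying $B^+_{\rm dR}$-lattices, using Berger's $B$-pairs [Ber] over the curve $X$. This replaces each $f_i$ by a class of weight two with coefficients in a representation of $\Gamma$. Because the weights are balanced, $\kappa$ is not affected.

In section 5 a Mayer–Vietoris argument writes $\ell_i$ as a sum of symbols over the edges of the dual graph. The symbol, recalled in section 3, is Besser's double index [Be]. It is also the regulator used by Pál [Pa] for $K_2$ of Mumford curves.

In section 6 we find the same sums in the derivative of $\Theta^*$. The idea of removing an Euler factor along a hyperplane goes back to Greenberg and Stevens [GSt]; for triple products compare [GSe] and [BSV]. The appendix verifies the interpolation property of $\Theta$ in our normalisation.

**Notation.** We fix a finite extension $E$ of $\mathbb Q_p$ containing all Hecke eigenvalues in question, and a finite extension $K$ of $\mathbb Q_{p^2}(\sqrt p)$. Put $E_K=K\otimes_{\mathbb Q_p}E$. We normalise $\operatorname{ord}p=1$ and $\log p=0$. The pair $(\operatorname{ord},\log)$ identifies $H^1(K,E(1))$ with $E\oplus E_K$, and $\exp(x)$ denotes the element $(0,x)$. Kummer classes are written additively. Cohomology of rigid spaces is pro-étale. Indices $i$ are read modulo $3$.

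## 2 Monodromy modules and change of weights

In this section we compare the cohomology of $V$ with that of a tensor product of three representations of Tate curve type.

Let $Y$ be $\operatorname{Spa}K$ or a smooth rigid curve over $K$. On $Y$ we have the period sheaves $\mathbb B_e=\mathbb B_{\rm cris}^{\phi=1}$ and $\mathbb B^+=\mathbb B_{\rm dR}^+\subset\mathbb B_{\rm dR}$. They satisfy $t^j\mathbb B^+/t^{j+1}\mathbb B^+=\widehat{\mathcal O}(j)$, and there is the fundamental exact sequence
$$0\to\mathbb Q_p\to\mathbb B_e\oplus\mathbb B^+\to\mathbb B_{\rm dR}\to0$$
(see [Sch1], [KL], [LB]). We extend coefficients to $E$ without changing the notation.

A *pair* $\mathcal W=(W_e,W^+)$ consists of a locally free $\mathbb B_e$-module $W_e$ and a $\mathbb B^+$-lattice $W^+$ in $W_{\rm dR}=W_e\otimes\mathbb B_{\rm dR}$. Let $H^*(Y,\mathcal W)$ be the hypercohomology of the complex $W_e\oplus W^+\to W_{\rm dR}$. We use four formal properties.

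1. A local system defines a pair with the same cohomology.
2. Pairings of pairs induce cup products. These are functorial and extend the usual ones.
3. If $\mathcal W'\subset\mathcal W$ have the same $\mathbb B_e$-module, the cone of $R\Gamma(Y,\mathcal W')\to R\Gamma(Y,\mathcal W)$ is $R\Gamma(Y,W^+/W'^+)$.
4. For $Y=\operatorname{Spa}K$ there is a functorial map $\exp:H^0(K,W_{\rm dR})\to H^1(K,\mathcal W)$. For a Galois representation it is the Bloch–Kato exponential.

**Lemma 2.1.** *Let $\mathcal E$ be a vector bundle on a smooth proper curve $Y/K$. Then $H^*(Y,\mathcal E\otimes\widehat{\mathcal O}(j))=0$ for $j\ne0,1$, and $H^0(Y,\mathcal E\otimes\widehat{\mathcal O}(j))=0$ for $j\neq0$.*

*Proof.* By [Sch2, Prop. 3.23] the cohomology over $\mathbb C_p$ is the abutment of a spectral sequence with terms $H^a(Y,\mathcal E\otimes\Omega^b)\otimes_K\mathbb C_p(j-b)$, where $b=0,1$. By Tate's theorem $H^*(K,\mathbb C_p(j))=0$ for $j\ne0$. □

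Let $f$ be a newform of weight $2m+2$ and trivial character whose level is exactly divisible by $p$. Let $V_f$ be the twist of its Galois representation with $V_f\cong V_f^*(1)$. If necessary we twist its restriction to $G_{\mathbb Q_p}$ by the unramified quadratic character, which has no effect over $K$.

The module $D_{\rm st}(V_f)$ has Frobenius eigenvalues $1$ and $p^{-1}$, and its monodromy operator $N$ is non-zero [Sa]. The filtration jumps in degrees $-m-1$ and $m$. By weak admissibility the line $\operatorname{Fil}^m$ differs from $\ker N$.

Keep $\phi$, $N$ and this line, and move the jumps to $-1$ and $0$. The result is again admissible. It belongs to an extension
$$0\to E(1)\to V_f^\flat\to E\to0,$$
whose class $q\in H^1(\mathbb Q_p,E(1))$ we normalise by $\operatorname{ord}q=1$. Then $\mathcal L=\log q$ is the Fontaine–Mazur $\mathcal L$-invariant of $f$.

By construction $V_f$ and $V_f^\flat$ have the same $\mathbb B_e$-module and the same underlying de Rham module. Let $\eta$ be the canonical basis of $D_{\rm dR}(E(1))$, and let $\omega$ be the vector in the Hodge line which maps to $1\in D_{\rm dR}(E)$. The two lattices are
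$$V_f\otimes\mathbb B^+=t^{m+1}\mathbb B^+\eta\oplus t^{-m}\mathbb B^+\omega,\qquad V^\flat_f\otimes\mathbb B^+=t\,\mathbb B^+\eta\oplus\mathbb B^+\omega.\tag{2}$$

Now take three such forms, of weights $k_i=2m_i+2$, and mark the objects attached to $f_i$ with the index $i$. Put $r_1=m_2+m_3-m_1$, and define $r_2,r_3$ cyclically. The weights are balanced exactly when all $r_i\ge0$, and we assume this from now on. Set
$$V=V_1\otimes V_2\otimes V_3(-1),\qquad V^\flat=V_1^\flat\otimes V_2^\flat\otimes V_3^\flat(-1).$$

Their common de Rham module $D$ over $E_K$ has a basis of monomials in the $\eta_i$ and $\omega_i$. Both lattices are diagonal in this basis. Up to cyclic permutation, the exponents of $t$ are as follows.

| | $\eta_1\eta_2\eta_3$ | $\omega_1\eta_2\eta_3$ | $\eta_1\omega_2\omega_3$ | $\omega_1\omega_2\omega_3$ |
|---|---|---|---|---|
| $V$ | $2+\sum m_i$ | $1+r_1$ | $-r_1$ | $-1-\sum m_i$ |
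| $V^\flat$ | $2$ | $1$ | $0$ | $-1$ |

So $\operatorname{Fil}^0D$ is the same for $V$ and $V^\flat$. The quotient $D/\operatorname{Fil}^0$ has the basis
$$w_0=\eta_1\eta_2\eta_3,\quad w_1=\omega_1\eta_2\eta_3,\quad w_2=\eta_1\omega_2\eta_3,\quad w_3=\eta_1\eta_2\omega_3.$$
The exponential is injective on $D/\operatorname{Fil}^0$, since $N$ is injective on the part of slope $0$.

Let $\mathcal V$ be the pair whose lattice is the intersection of the two lattices. For a smooth proper geometrically connected curve $Y/K$ and a representation $W$, let $\operatorname{Tr}:H^3(Y,W(1))\to H^1(K,W)$ be the trace map.

**Lemma 2.2.** *(a) The map $H^1(K,\mathcal V)\to H^1(K,V^\flat)$ is bijective. The resulting map $\vartheta:H^1(K,V^\flat)\to H^1(K,V)$ commutes with the exponentials.*

*(b) If $x\in H^3(Y,V(1))$ and $x^\flat\in H^3(Y,V^\flat(1))$ are the images of one class in $H^3(Y,\mathcal V(1))$, then $\operatorname{Tr}x=\vartheta(\operatorname{Tr}x^\flat)$.*

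*Proof.* Since $r_i\ge0$, the table shows that the quotient of the lattice of $V^\flat$ by that of $\mathcal V$ has graded pieces $\widehat{\mathcal O}(j)$ with $j\ge1$. Part (a) follows from Tate's theorem and properties 3 and 4.

For (b), consider the natural map
$$H^3\big(K,R\Gamma(Y_{\mathbb C_p},E)\otimes\mathcal W(1)\big)\to H^3(Y,\mathcal W(1)).$$
It is bijective for $\mathcal W=V$ and $\mathcal W=V^\flat$. Neither side changes when $V^\flat$ is replaced by $\mathcal V$. Indeed, after the twist the graded pieces have $j\ge2$. They contribute nothing on the right by Lemma 2.1, and nothing on the left by the Hodge–Tate decomposition of $Y$.

Hence the map is bijective for $\mathcal V$ too. The projection $R\Gamma(Y_{\mathbb C_p},E)\to E(-1)[-2]$ then defines a trace for $\mathcal V$ which is compatible with the other two. □

## 3 Units and symbols on the $p$-adic upper half plane

Let $\mathcal H_p=\mathbb P^1-\mathbb P^1(\mathbb Q_p)$ over $K$, and let $\mathcal T$ be the Bruhat–Tits tree.

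A basis $w,w'$ of $\mathbb Q_p^2$ is *adapted* to an oriented edge $e$ if $o(e)=[\langle w,w'\rangle]$ and $t(e)=[\langle w,pw'\rangle]$. Given such a basis, we write $x=x_1w+x_2w'$ and use the coordinate $\zeta=x_2/x_1$ on $\mathbb P^1$. Its value at a vector $x$ is denoted $\zeta_x$. The ends through $e$ form the set $U(e)=\{|x_2|<|x_1|\}$, whose complement is $U(\bar e)$.

Let $C_e$ be the circle $|\zeta|=|p|^{1/2}$. For a vertex $v$, let $Y_v$ be the affinoid lying over the ball of radius $\frac12$ around $v$.

Let $Y\subset\mathcal H_p$ be an affinoid obtained from $\mathbb P^1$ by removing finitely many open discs with rational centres. Then $\operatorname{Pic}Y=0$. By Kummer theory every $u\in H^1(Y,E(1))$ is an $E$-linear combination of the classes of constants, of quotients of linear forms, and of units close to $1$. We call such classes *units*. A unit has a valuation $\operatorname{ord}u$, which is a piecewise linear function on the tree, and a logarithm $\log u$, which is a Coleman primitive of $\operatorname{dlog}u$.

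On $C_e$ a unit has a unique expression
$$u=\gamma+c\,[\zeta]+\exp(g).\tag{3}$$
Here $\gamma\in H^1(K,E(1))$, $g$ is a Laurent series without constant term, and $c=\operatorname{Res}_e\operatorname{dlog}u\in E$. For a unit on $\mathcal H_p$, the number $c$ is also the slope of $\operatorname{ord}u$ along $e$. Define
$$\langle u,u'\rangle_e=c'\gamma-c\gamma'+\exp(\operatorname{Res}g\,dg')\in H^1(K,E(1)).\tag{4}$$

Let $\Gamma\subset \mathrm{SL}_2(\mathbb Q_p)$ be discrete and cocompact, with torsion free image in $\mathrm{PGL}_2(\mathbb Q_p)$. Put $X_\Gamma=\Gamma\backslash\mathcal H_p$. Let $\mathcal E$ be a set of representatives for the $\Gamma$-orbits of edges, each oriented from its even to its odd vertex.

The images of the $Y_v$ with $v$ even and with $v$ odd form a covering of $X_\Gamma$ by two open sets. Their intersection is $\coprod_{e\in\mathcal E}C_e$. Let $\partial_e:H^2(C_e,E(2))\to H^3(X_\Gamma,E(2))$ be the Mayer–Vietoris boundary.

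**Lemma 3.1.** *Up to a universal sign, $\operatorname{Tr}\partial_e(u\cup u')=\langle u,u'\rangle_e$.*

We fix the sign of $\operatorname{Tr}$ so that this sign is $+$.

*Proof.* The boundary factors through the cohomology with compact support of the annulus $|p|<|\zeta|<1$. The trace is compatible with open immersions [Bk, §6.2]. So we may replace $X_\Gamma$ by $\mathbb P^1$, covered by two closed discs which meet in $C_e$.

For every $j$, an invertible function on $C_e$ is a rational function times a $p^j$-th power. We may therefore assume that $u$ and $u'$ are rational functions. After enlarging $K$, we may assume that their zeros and poles are $K$-rational. The Gysin sequence then shows that the left side is the sum of the tame symbols $u^{\operatorname{ord}_au'}/u'^{\,\operatorname{ord}_au}$ over the points $a$ of the inner disc.

It remains to compare this sum with (4) on generators. These are the constants, $\zeta$, $1-a/\zeta$ and $1-\zeta/b$, with $a$ inside and $b$ outside $C_e$. Up to antisymmetry, the only non-zero values on either side are
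$$\langle\gamma,\zeta\rangle=\gamma,\qquad \langle1-a/\zeta,\,1-\zeta/b\rangle=\exp(-\log(1-a/b)).\qquad\square$$

**Lemma 3.2.** $H^1(\mathcal H_p,E)=H^1(K,E)$.

*Proof.* By [CDN, Theorem 1.3], the group $H^1(\mathcal H_{p,\mathbb C_p},\mathbb Q_p(1))$ is an extension of the dual of the Steinberg representation, with trivial Galois action, by $\mathcal O(\mathcal H_{p,\mathbb C_p})/\mathbb C_p$. After twisting by $\mathbb Q_p(-1)$, neither term has Galois invariants. Now apply the Hochschild–Serre spectral sequence. □

## 4 Cohomology classes attached to modular forms

In this section we attach a system of vector valued units on $\mathcal H_p$ to a modular form of any even weight.

Let $N^-$ be a product of an odd number of distinct primes different from $p$, and let $N^+$ be prime to $pN^-$. Let $X/\mathbb Q$ be the Shimura curve of discriminant $pN^-$ and level $N^+$. Let $\Gamma\subset\mathrm{SL}_2(\mathbb Q_p)$ be the group of elements of norm one in an Eichler $\mathbb Z[1/p]$-order of level $N^+$ in the definite quaternion algebra of discriminant $N^-$. All our newforms have level divisible by $pN^-$ and dividing $pN^-N^+$.

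We assume that $\Gamma/\{\pm1\}$ is torsion free. In general one works on a congruence covering, which multiplies both sides of our formulas by its degree.

For $n=2m$, let $S_n$ be the $E$-dual of the space of homogeneous polynomials of degree $n$ on $\mathbb Q_p^2$. It defines a local system on $X_\Gamma$. We identify $S_2$ with $\mathfrak{sl}_2$, and $S_n$ with the harmonic part of $\operatorname{Sym}^mS_2$. The bundle $S_n\otimes\mathcal O$ has its tautological filtration, with jumps in degrees $-m,\dots,m$. The last step $\operatorname{Fil}^m$ is generated by $\operatorname{ev}_\zeta:P\mapsto P(1,\zeta)$.

Let $\mathbb L_2$ be the local system of traceless endomorphisms of the rational Tate module of the universal abelian surface which commute with the quaternionic action. Let $\mathbb L_n$ be the harmonic part of $\operatorname{Sym}^m\mathbb L_2$. Up to a Tate twist these are the sheaves of [IS, §5].

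We use the following known form of $p$-adic uniformisation.

**Theorem 4.1.** *We have $X_K\cong X_\Gamma$. There is a Hecke equivariant isomorphism of sheaves of Lie algebras $\mathbb L_2\otimes\mathbb B_e\cong S_2\otimes\mathbb B_e$, and hence an isomorphism $\mathbb L_n\otimes\mathbb B_e\cong S_n\otimes\mathbb B_e$. The lattices $L^+=\mathbb L_n\otimes\mathbb B^+$ and $S^+=S_n\otimes\mathbb B^+$ satisfy*
$$(L^+\cap t^jS^+)/(L^+\cap t^{j+1}S^+)=\operatorname{Fil}^{-j}\otimes\,\widehat{\mathcal O}(j).$$
*In particular $t^mS^+\subset L^+\subset t^{-m}S^+$.*

The first statement is the theorem of Čerednik and Drinfeld [BC]. Over $\mathcal H_p$ the universal $p$-divisible group is isogenous modulo $p$ to a constant one, and its filtered isocrystal is computed in [IS, §5]. The crystalline comparison for $p$-divisible groups (see [SW]) gives the second statement. The third is [Sch1, Prop. 7.9].

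Let $f$ have weight $k=n+2$. An *eigenclass* for $f$ is an element
$$\varepsilon\in H^1(X,\mathbb L_n\otimes V_f)$$
on which the good Hecke operators of $X$ act through the eigenvalues of $f$.

Eigenclasses correspond bijectively to the Galois invariant eigenvectors in $H^1(X_{\overline{\mathbb Q}},\mathbb L_n)\otimes V_f$. Indeed, $H^0(X_{\overline{\mathbb Q}},\mathbb L_n)$ vanishes for $n>0$, and for $n=0$ the operator $T_l$ acts on it by $l+1\ne a_l(f)$. So the space of eigenclasses has the same dimension as the $f$-eigenspace in the space $M_k(\Gamma)$ of rigid analytic modular forms.

Now restrict to $X_K$. The local systems $\mathbb L_n\otimes V_f$ and $S_n\otimes V_f^\flat$ have the same $\mathbb B_e$-module. By (2), their lattices are
$$t^{m+1}L^+\eta\oplus t^{-m}L^+\omega\qquad\text{and}\qquad tS^+\eta\oplus S^+\omega.$$
Let $\mathcal G$ be the pair whose lattice is their intersection, $t^{m+1}L^+\eta\oplus S^+\omega$.

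**Proposition 4.2.** *Let $\varepsilon$ be an eigenclass.*

*(a) The class $\varepsilon$ has a unique lift $\tilde\varepsilon\in H^1(X_K,\mathcal G)$. Denote by $\varepsilon^\flat$ its image in $H^1(X_K,S_n\otimes V^\flat_f)$.*

*(b) For each vertex $v$ there is a unique $u_v\in H^1(\mathcal H_p,S_n(1))$ which maps to the pull-back of $\varepsilon^\flat$ and satisfies $(\operatorname{ord}u_v)(v)=0$. The system $(u_v)$ is $\Gamma$-equivariant.*

*(c) There is a form $f^{\rm rig}\in M_k(\Gamma)$ such that $\operatorname{dlog}u_v=f^{\rm rig}(\zeta)\operatorname{ev}_\zeta d\zeta$ for all $v$. If $c(e)\in S_n$ denotes the residue of this differential along $e$, then*
$$u_{t(e)}-u_{o(e)}=-c(e)\,q.\tag{5}$$

*(d) The map $\varepsilon\mapsto f^{\rm rig}$ is a bijection from the eigenclasses to the $f$-eigenspace of $M_k(\Gamma)$ over $E$.*

*Proof.* (a) By Theorem 4.1, the graded pieces of $t^{-m}L^+/S^+$ are vector bundles tensored with $\widehat{\mathcal O}(j)$ for $j<0$. Apply Lemma 2.1.

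(b) By Lemma 3.2, the image of $\varepsilon^\flat$ in $H^1(\mathcal H_p,S_n)$ lies in $H^1(K,E)\otimes S_n^\Gamma$. This group is zero if $n>0$. If $n=0$, then $T_l$ acts on it by $l+1$. In both cases the image vanishes.

So the pull-back of $\varepsilon^\flat$ comes from $H^1(\mathcal H_p,S_n(1))$, and its preimage is unique up to $S_n\cdot q$. Since $\operatorname{ord}q=1$, the condition at $v$ singles out one preimage. Equivariance follows from uniqueness.

(c) Any two of the $u_v$ differ by an element of $S_n\cdot q$. Taking valuations gives (5).

Since $\varepsilon^\flat$ comes from $\mathcal G$, its image in $H^1(X_K,tS^+/t^{m+1}L^+)$ is zero. This sheaf surjects onto $\big((S_n\otimes\mathcal O)/\operatorname{Fil}^m\big)\otimes\widehat{\mathcal O}(1)$. The map induced on $H^1$ by $\mathbb Q_p(1)\to\widehat{\mathcal O}(1)$ is $\operatorname{dlog}$ [Sch2, Lemma 3.24]. Hence the $\Gamma$-invariant differential $\operatorname{dlog}u_v$ has values in $\operatorname{Fil}^m$, as claimed.

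(d) The construction commutes with the Hecke operators. The form $f^{\rm rig}$ is defined over $E$, because its residues are and a form is determined by its residues [Te]. The dimensions agree, so it suffices to prove injectivity.

If $f^{\rm rig}=0$, then $u_v$ is a constant in $S_n^\Gamma\otimes H^1(K,E(1))$. It vanishes by the argument in (b). Then $\varepsilon^\flat$ comes from $H^1(\Gamma,S_n)\otimes(V_f^\flat)^{G_K}=0$. Finally, $H^0(X_K,tS^+/t^{m+1}L^+)=0$ by Lemma 2.1, so $\tilde\varepsilon=0$. □

**Remark 4.3.** By (5), the Coleman primitives $\log u_v$ jump by $-\mathcal Lc(e)$ along $e$. This is the equality of the $\mathcal L$-invariants of Fontaine–Mazur and Teitelbaum, which is the theorem of [IS, §6].

For an edge $e$ put $u_e=\frac12(u_{o(e)}+u_{t(e)})$. Its valuation vanishes on $C_e$. Thus in the expansion (3) we have
$$u_e=\gamma+c(e)[\zeta]+\exp(g),\qquad\operatorname{ord}\gamma=-\tfrac12c(e).\tag{6}$$

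## 5 The $p$-adic Abel–Jacobi image of the diagonal cycle

Fix non-zero eigenclasses $\varepsilon_1,\varepsilon_2,\varepsilon_3$ for three newforms of balanced weights $k_i=n_i+2$. We mark the objects of section 4 with the index $i$. By Proposition 4.2, the $f_i^{\rm rig}$ can be any non-zero eigenforms in the respective eigenspaces.

The invariant polynomial
$$\Phi(x,y,z)=(y\wedge z)^{r_1}(z\wedge x)^{r_2}(x\wedge y)^{r_3}$$
defines a trilinear form on $S_{n_1}\times S_{n_2}\times S_{n_3}$. When we apply $\Phi$, the tensor factors are understood to be put in the order $1,2,3$.

The form $\Phi$ can be written in terms of the bracket and the trace form of $\mathfrak{sl}_2$. It therefore also defines a form on $\mathbb L_{n_1}\otimes\mathbb L_{n_2}\otimes\mathbb L_{n_3}$, compatibly with Theorem 4.1. By duality we get an algebraic section of this sheaf. Its push-forward along the diagonal $X\to X^3$ is the class of the generalised Gross–Kudla–Schoen cycle (compare [DR], [BSV]).

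By the projection formula, the component of its Abel–Jacobi image cut out by the $\varepsilon_i$ is
$$\kappa=\operatorname{Tr}\,\Phi(\varepsilon_1\cup\varepsilon_2\cup\varepsilon_3)\in H^1(\mathbb Q,V).$$
This expression fixes our normalisation of $\kappa$.

**Theorem 5.1.** *The restriction of $\kappa$ to $G_K$ is $\exp(\ell_0w_0+\ell_1w_1+\ell_2w_2+\ell_3w_3)$ for some $\ell_0\in E_K$, where*
$$\ell_i=\sum_{e\in\mathcal E}\Phi\big(c_i(e),\ \log\langle u_{i+1,e},u_{i+2,e}\rangle_e\big),\qquad i=1,2,3.$$

*Proof.* The form $\Phi$ maps $\mathcal G_1\otimes\mathcal G_2\otimes\mathcal G_3$ into both $V(1)$ and $V^\flat(1)$, hence into $\mathcal V(1)$. Apply Lemma 2.2 to $\Phi(\tilde\varepsilon_1\cup\tilde\varepsilon_2\cup\tilde\varepsilon_3)$. It shows that it is enough to prove the theorem for
$$\kappa^\flat=\operatorname{Tr}\,\Phi(\varepsilon_1^\flat\cup\varepsilon_2^\flat\cup\varepsilon_3^\flat)\in H^1(K,V^\flat).$$

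The representation $V^\flat$ has a filtration $W_2\subset W_1\subset W_0\subset V^\flat$ with
$$W_2=E(2),\qquad W_1/W_2=E(1)^3,\qquad W_0/W_1=E^3.$$
We number the copies of $E(1)$ so that the $i$-th corresponds to $w_i$. The connecting map sends the standard basis of $W_0/W_1$ to the following elements of $H^1(K,E(1))^3$:
$$\pi_1=(0,q_3,q_2),\qquad\pi_2=(q_3,0,q_1),\qquad\pi_3=(q_2,q_1,0).$$
So the $\pi_i$ have image zero in $H^1(K,V^\flat/W_2)$.

We compute $\kappa^\flat$ modulo $W_2$ with the covering of section 3, using Godement cochains. A cochain of degree $j$ on $X_\Gamma$ is a pair $(x,y)$. Here $x$ is a $j$-cochain on the $Y_v$ and $y$ is a $(j-1)$-cochain on the circles. Write $x^o$ and $x^t$ for the restrictions of $x$ to $C_e$ from $Y_{o(e)}$ and $Y_{t(e)}$. The differential and the cup product are
$$d(x,y)=(dx,\;x^t-x^o-dy),\qquad (x,y)(x',y')=(xx',\;y\,x'^t+(-1)^jx^oy').$$
The boundary $\partial$ sends $y$ to $(0,-y)$.

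Represent $\varepsilon_i^\flat$ by $(x_i,y_i)$, where $x_i$ has values in $S_{n_i}(1)$ and represents $u_{i,v}$ on $Y_v$. Modulo $S_{n_i}(1)$, the cochain $y_i$ is then a cocycle, hence a constant. By (5) this constant is $-c_i(e)$.

The triple product is
$$\big(x_1x_2x_3,\ \ y_1x_2^tx_3^t-x_1^oy_2x_3^t+x_1^ox_2^oy_3\big).$$
After we apply $\Phi$, its first entry has values in $W_2(1)$ and its second in $W_1(1)$. By Lemma 3.1, the class $\kappa^\flat$ modulo $W_2$ is the image of
$$z'=\sum_{e\in\mathcal E}\Big(\Phi(c_1,\langle u_2^t,u_3^t\rangle),\ \Phi(c_2,\langle u_3^t,u_1^o\rangle),\ \Phi(c_3,\langle u_1^o,u_2^o\rangle)\Big)\in H^1(K,W_1/W_2).$$

Define $z$ in the same way, with every $u_i^o$ and $u_i^t$ replaced by $u_{i,e}$. Put $\tau=\sum_e\Phi(c_1(e),c_2(e),c_3(e))$. We have $u_i^o=u_{i,e}+\frac12c_iq_i$ and $u_i^t=u_{i,e}-\frac12c_iq_i$. So (4) gives
$$z'-z=\tfrac\tau2\,(q_3-q_2,\;-q_1-q_3,\;q_1-q_2)=\tfrac\tau2\,(\pi_2-\pi_3-\pi_1).$$
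Hence $z$ and $z'$ have the same image in $H^1(K,V^\flat/W_2)$.

By (4) and (6), every symbol occurring in $z$ has valuation zero. Therefore $z=(\exp\ell_1,\exp\ell_2,\exp\ell_3)$. It follows that $\kappa^\flat-\exp(\ell_1w_1+\ell_2w_2+\ell_3w_3)$ comes from $H^1(K,E(2))$. This group is $\exp(E_Kw_0)$. □

## 6 Derivatives of triple product $p$-adic $L$-functions

In this section we define $\Theta$ and compute its leading term. We begin with the distributions attached to a Coleman family.

For a character $\chi$ of $\mathbb Q_p^*$, let $I_n(\chi)$ be the space of locally analytic functions $h$ on $\mathbb Q_p^2-\{0\}$ with $h(ax)=a^n\chi(a)h(x)$. The form $f^{\rm rig}$ has a $\Gamma$-invariant boundary distribution $\mu_0$ on $I_n(1)$ [Te]. It kills polynomials and satisfies
$$\mu_0(P\cdot1_{U(e)})=c(e)(P),\qquad f^{\rm rig}(\zeta)=\int\frac{x_1^{n+1}}{x_1\zeta-x_2}\,d\mu_0.\tag{7}$$

The slope of $f$ is not critical, so $f$ lies in a Coleman family. Let $\alpha(s)$ be its $U_p$-eigenvalue in weight $k+s$. Define the character $\chi$ by
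$$\chi(a)=\exp(s\log a)\quad(a\in\mathbb Z_p^*),\qquad\chi(p)=\alpha(s)^2/p^n.$$

On the definite quaternion algebra, the family gives a $\Gamma$-invariant distribution $\mu$ on $I_n(\chi)$. It depends analytically on $s$ near $0$, is an eigenvector of the good Hecke operators, and specialises to $\mu_0$ at $s=0$ ([Ch], [BDI]; for oldforms one applies the degeneracy maps). We need only these properties of $\mu$.

The next lemma is a version of the indefinite integral of [BD2] and [Se]. It includes the known formula for $\alpha'(0)$.

**Lemma 6.1.** *Modulo $s^2$ we have $\chi=1+s(\log-\mathcal L\operatorname{ord})$. In a basis adapted to $e$, and with $\gamma$ as in (6), we have for every polynomial $P$ of degree $n$*
$$\mu\big(P\chi(x_1)1_{U(e)}\big)+\mu\big(P\chi(x_2)1_{U(\bar e)}\big)\equiv s\big(\log\gamma+\tfrac12\mathcal Lc(e)\big)(P)\pmod{s^2}.\tag{8}$$
*The series $g$ in (6) is*
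$$g(P)=\int_{U(e)}P\log(1-\zeta_x/\zeta)\,d\mu_0+\int_{U(\bar e)}P\log(1-\zeta/\zeta_x)\,d\mu_0.\tag{9}$$

*Proof.* Write $\chi\equiv1+s\lambda$ with $\lambda=\log+\,b\operatorname{ord}$, and extend $\lambda$ to $\overline K^*$. Since $\mu_0(P)=0$, we can define a function $G$ on $\mathcal H_p(\overline K)$ by
$$\mu\big(P(x)(1+s\lambda(x_1\zeta-x_2))\big)\equiv s\,G(\zeta)(P)\pmod{s^2}.$$
For the same reason, $G$ does not change when $x_1\zeta-x_2$ is multiplied by a constant. So $G$ is independent of the basis and is $\Gamma$-equivariant.

We claim that
$$\big(G(\zeta)-G(\zeta')\big)(P)=\int P\,\lambda\Big(\frac{x_1\zeta-x_2}{x_1\zeta'-x_2}\Big)d\mu_0=\big(\lambda(u_v(\zeta))-\lambda(u_v(\zeta'))\big)(P).\tag{10}$$
The first equality is clear. We prove the second separately for $\operatorname{ord}$ and $\log$ in place of $\lambda$. For $\operatorname{ord}$, both sides have slope $c(e)(P)$ along each edge $e$. For $\log$, both sides are Coleman primitives of $P(1,\zeta)f^{\rm rig}(\zeta)d\zeta$. This follows from (7), because $P(x)-P(1,\zeta)x_1^n$ is divisible by $x_1\zeta-x_2$. Expanding the identity for $\log$ on $C_e$ gives (9).

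By (10), $h_v=G-\lambda(u_v)$ is constant. The system $(h_v)$ is equivariant, and (5) gives $h_{t(e)}-h_{o(e)}=\lambda(q)c(e)$. A non-zero equivariant harmonic cocycle has non-zero class in $H^1(\Gamma,S_n)$ [dS]. Hence $\lambda(q)=0$, which says that $b=-\mathcal L$.

It also follows that $h_v$ is independent of $v$ and $\Gamma$-invariant. So it vanishes if $n>0$. If $n=0$, both $G$ and $\lambda(u_v)$ are eigenfunctions of $T_l$ with eigenvalue $a_l(f)\ne l+1$, so again $h_v=0$.

Thus $G=\lambda(u_e)$. Comparing constant terms on $C_e$ gives (8). □

Let $\mu_i$ and $\chi_i$ belong to $f_i^{\rm rig}$, with variable $s_i$. Let $\psi_1$ be the square root of $\chi_2\chi_3\chi_1^{-1}$ which is trivial at the origin, and define $\psi_2,\psi_3$ cyclically. On $\mathbb Z_p^*$ we have $\psi_i=\exp(\rho_i\log)$, with $\rho_i$ as in (1).

The function
$$\mathcal K(x,y,z)=\Phi(x,y,z)\,\psi_1(y\wedge z)\,\psi_2(z\wedge x)\,\psi_3(x\wedge y)$$
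is $\mathrm{SL}_2(\mathbb Q_p)$-invariant, and has the homogeneity of $I_{n_i}(\chi_i)$ in its $i$-th variable. Let $O_v$ be the set of triples which lie in three different directions from the vertex $v$. The *balanced triple product $p$-adic $L$-function* is
$$\Theta(s_1,s_2,s_3)=\sum_{v\bmod\Gamma}\ \int_{O_v}\mathcal K\,d\mu_1d\mu_2d\mu_3 .$$
Its relation to central values is recalled in the appendix.

For a lattice $L$, let $\delta(L)$ be the valuation of a generator of $\bigwedge^2L$. Let $\operatorname{ord}_Lx$ be the largest $j$ with $x\in p^jL$. If $x$ and $y$ lie in different directions from $[L]$, then
$$\operatorname{ord}(x\wedge y)=\delta(L)+\operatorname{ord}_Lx+\operatorname{ord}_Ly.$$

On the plane $\rho_3=0$, that is $s_3=s_1+s_2$, the character $\psi_3$ is unramified. Put $\beta=\psi_3(p)$. For an oriented edge $e$ with $o(e)=[L]$, define $\mathcal K_e$ like $\mathcal K$, but with $\psi_3(x\wedge y)$ replaced by $\beta^{\delta(L)+\operatorname{ord}_Lx+\operatorname{ord}_Ly}$. Set
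$$\Theta^*(s_1,s_2)=\sum_{e\in\mathcal E}(\Theta_e+\Theta_{\bar e}),\qquad\Theta_e=\int_{U(\bar e)\times U(\bar e)\times U(e)}\mathcal K_e\,d\mu_1d\mu_2d\mu_3.$$

**Lemma 6.2.** *On the plane $\rho_3=0$ we have $\Theta=(1-\beta^{-1})\,\Theta^*$.*

*Proof.* Split the domain of each $\Theta_e$ in two. The triples for which $x$ and $y$ lie in different directions from $o(e)$ contribute $\Theta$ in total. For any other triple there is a unique edge $e'$ starting at $o(e)$ with $x,y\in U(e')$ and $z\notin U(e')$. On such triples $\mathcal K_e=\beta^{-1}\mathcal K_{\bar e'}$. They therefore contribute $\beta^{-1}\Theta^*$. □

We can now prove the main result. Let $\mathfrak m=(s_1,s_2,s_3)$, and let $\ell_1,\ell_2,\ell_3$ be the coordinates of $\log\kappa$ from Theorem 5.1.

**Theorem 6.3.** *We have*
$$\Theta^*\equiv\ell_2s_1-\ell_1s_2\pmod{\mathfrak m^2},$$
$$\Theta\equiv\ell_1\rho_1\sigma_1+\ell_2\rho_2\sigma_2+\ell_3\rho_3\sigma_3\pmod{\mathfrak m^3}.$$

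*Proof.* We first work on the plane $\rho_3=0$ and modulo $\mathfrak m^2$. Here $\rho_1=s_2$ and $\rho_2=s_1$. By Lemma 6.1,
$$\beta-1\equiv\tfrac12(s_3\mathcal L_3-s_1\mathcal L_1-s_2\mathcal L_2)=\sigma_2=-\sigma_1.\tag{11}$$

Fix $e\in\mathcal E$ and an adapted basis $w,w'$, and put $\Delta=w\wedge w'$. Write $c_i,\gamma_i,g_i$ for the terms of (6), and put $d_i=\log\gamma_i$. Let $M_i^+$ and $M_i^-$ be the first and second summands on the left of (8), viewed as functionals in $P$. Then $M_i^+\equiv c_i$ modulo $\mathfrak m$, and
$$A_i:=M_i^++M_i^-\equiv s_i\big(d_i+\tfrac12\mathcal L_ic_i\big).$$

On the domain of $\Theta_e$ we have $y\wedge z=-\Delta y_2z_1(1-\zeta_z/\zeta_y)$, and a similar expression for $z\wedge x$. Put $\Psi=(\psi_1\psi_2\psi_3)(\Delta)$. Then
$$\mathcal K_e\equiv\Psi\,\Phi\;\chi_1(x_2)\chi_2(y_2)\chi_3(z_1)\Big(1+s_2\log\big(1-\tfrac{\zeta_z}{\zeta_y}\big)+s_1\log\big(1-\tfrac{\zeta_z}{\zeta_x}\big)\Big).$$
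On the domain of $\Theta_{\bar e}$ we find in the same way
$$\mathcal K_{\bar e}\equiv\beta\,\Psi\,\Phi\;\chi_1(x_1)\chi_2(y_1)\chi_3(z_2)\Big(1+s_2\log\big(1-\tfrac{\zeta_y}{\zeta_z}\big)+s_1\log\big(1-\tfrac{\zeta_x}{\zeta_z}\big)\Big).$$

The terms without logarithms contribute to $\Psi^{-1}(\Theta_e+\Theta_{\bar e})$ the amount
$$\Phi(M_1^-,M_2^-,M_3^+)+\beta\,\Phi(M_1^+,M_2^+,M_3^-).$$
Substituting $M_i^-=A_i-M_i^+$, this becomes
$$-\Phi(A_1,c_2,c_3)-\Phi(c_1,A_2,c_3)+\Phi(c_1,c_2,A_3)-(\beta-1)\Phi(c_1,c_2,c_3).$$
By (11) the multiples of $\Phi(c_1,c_2,c_3)$ cancel. Since $s_3=s_1+s_2$, what remains is
$$s_1\Phi(c_2,\,d_3c_1-c_3d_1)-s_2\Phi(c_1,\,d_2c_3-c_2d_3).$$

For the logarithmic terms, note that
$$\operatorname{Res}\,\log(1-a/\zeta)\,d\log(1-\zeta/b)=-\log(1-a/b)$$
when $a$ is inside and $b$ is outside $C_e$. By (9), the value of $\operatorname{Res}g_2\,dg_3$ on $P(y)Q(z)$ is therefore
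$$\int_{U(\bar e)\times U(e)}PQ\log\big(1-\tfrac{\zeta_z}{\zeta_y}\big)-\int_{U(e)\times U(\bar e)}PQ\log\big(1-\tfrac{\zeta_y}{\zeta_z}\big).$$
The integral over $x$ gives $-c_1$ in $\Theta_e$ and $c_1$ in $\Theta_{\bar e}$. So the logarithms involving $y$ contribute $-s_2\Phi(c_1,\operatorname{Res}g_2dg_3)$. Those involving $x$ contribute
$$-s_1\Phi(c_2,\operatorname{Res}g_1dg_3)=s_1\Phi(c_2,\operatorname{Res}g_3dg_1).$$

The total lies in $\mathfrak m$, so the factor $\Psi$ can be dropped. Comparing with (4), we get
$$\Theta_e+\Theta_{\bar e}\equiv s_1\Phi\big(c_2,\log\langle u_{3,e},u_{1,e}\rangle_e\big)-s_2\Phi\big(c_1,\log\langle u_{2,e},u_{3,e}\rangle_e\big).$$
Summing over $e$ and applying Theorem 5.1 gives the first formula.

By Lemma 6.2 and (11), on the plane $\rho_3=0$ we now have
$$\Theta\equiv\sigma_2(\ell_2\rho_2-\ell_1\rho_1)=\sum_i\ell_i\rho_i\sigma_i\pmod{\mathfrak m^3}.$$
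The definition of $\Theta$ and the formula of Theorem 5.1 are invariant under cyclic permutation of the indices. So the same congruence holds on the planes $\rho_1=0$ and $\rho_2=0$. A polynomial of degree at most two which vanishes on three distinct planes is zero. This proves the second formula. □

**Corollary 6.4.** *The function $\Theta$ vanishes to order at least two at the origin. The order is exactly two if and only if the $\mathcal L_i$ are not all equal and $(\ell_1,\ell_2,\ell_3)\ne0$. In that case the diagonal cycle has infinite order in the Chow group, and its Abel–Jacobi class is non-zero already in $H^1_f(\mathbb Q_p,V)$.*

*Proof.* If the $\mathcal L_i$ are all equal, then all $\sigma_i$ vanish. Otherwise the linear form (11) is non-zero on the plane $\rho_3=0$. The quadratic term of $\Theta$ then vanishes on that plane only if $\ell_1=\ell_2=0$. The same argument applies to the other two planes. The last assertion follows from the injectivity of the exponential. □

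**Remark 6.5.** Let $f_1$ belong to an elliptic curve $A/\mathbb Q$. Let $f_2=f_3$ be of any even weight, with $\varepsilon_2=\varepsilon_3$. The antisymmetry of (4) gives $\ell_1=0$ and $\ell_3=-\ell_2$. Hence
$$\Theta\equiv\tfrac12(\mathcal L_2-\mathcal L_1)\,\ell_2\,s_1^2\pmod{\mathfrak m^3}.$$
The pairing $V_2\otimes V_2\to E(1)$ sends $\kappa$ to a class in $H^1(\mathbb Q,V_pA)\otimes E$, whose logarithm is $\ell_2$ times a non-zero constant. In weight two this is the class of a Chow–Heegner point in the sense of [DRS]. So the second derivative of $\Theta$ computes the formal logarithm of a global point on $A$.

## 7 Appendix: the interpolation property

Let $s$ be a $p$-adically small triple of integers such that $2(p-1)$ divides each $\rho_i$ and $r_i+\rho_i\ge0$. Let $\Phi'$ be defined like $\Phi$, with exponents $r_i+\rho_i$. Put
$$b_i=\psi_i(p)p^{-\rho_i},\qquad B=b_1b_2b_3,\qquad\theta_i=B/b_i=\alpha_i(s_i)^2/p^{n_i+s_i}.$$

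The functionals $\varphi_i(L):P\mapsto\mu_i(P(x)\,\theta_i^{\operatorname{ord}_Lx})$ define a form of weight $k_i+s_i$ and level prime to $p$ on the definite quaternion algebra. The classical trilinear period of these three forms is
$$I=\sum_{[L]\bmod\Gamma}B^{\delta(L)}\,\Phi'\big(\varphi_1(L),\varphi_2(L),\varphi_3(L)\big).$$
By [GK] and [Ic], $I^2$ is the central value of the triple product $L$-function, up to Petersson norms and local factors.

**Proposition 7.1.** *We have*
$$\Theta(s)\prod_i(1-\theta_i^{-1})=I\cdot(1-pB^{-1})\prod_i(1-b_i^{-1}).$$

*Proof.* The period $I$ is the sum over the vertices $v=[L]$ of the integrals of
$$\mathcal P_v=\Phi'\,B^{\delta(L)}\theta_1^{\operatorname{ord}_Lx}\theta_2^{\operatorname{ord}_Ly}\theta_3^{\operatorname{ord}_Lz}.$$
On $O_v$ this function equals $\mathcal K$. Sorting the triples by their directions from $v$ gives
$$I=\Theta+I_1+I_2+I_3+I_0.$$
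Here $I_0$ comes from triples lying in a single direction, and $I_i$ comes from triples in which only the $i$-th entry lies apart.

The ratio $\mathcal P_{t(e)}/\mathcal P_{o(e)}$ is $B$ if all three entries lie in $U(e)$. It is $b_i$ if all but the $i$-th do. Re-indexing by $t(e)$, as in Lemma 6.2, gives
$$b_iI_i=\Theta+I_i,\qquad BI_0=(p-2)\Theta+(p-1)(I_1+I_2+I_3)+pI_0 .$$
Hence $(B-p)I=(B-2)\Theta+(B-1)(I_1+I_2+I_3)$. Multiply this by $\prod_i(b_i-1)$ and use the identity
$$(B-2)\prod_i(b_i-1)+(B-1)\sum_{i<j}(b_i-1)(b_j-1)=\prod_i(\theta_i-1).$$
Dividing by $B^2=\theta_1\theta_2\theta_3$ gives the result. □
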